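\documentclass[10pt]{article}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\subsubsection}[runin]{\normalfont\itshape}{\thesubsubsection.}{0.5em}{}[]
\newtheorem{introthm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newcommand{\on}{\operatorname}
\newcommand{\Coh}{\on{Coh}}\newcommand{\Perf}{\on{Perf}}\newcommand{\Par}{\on{Par}}
\newcommand{\Bas}{\on{Bas}}\newcommand{\Eis}{\on{Eis}}\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}\newcommand{\Ad}{\on{Ad}}\newcommand{\Free}{\on{Free}}
\newcommand{\Ch}{\on{Ch}}\newcommand{\St}{\on{St}}\newcommand{\Br}{\on{Br}}
\newcommand{\Tate}{\mathrm{Tate}}\newcommand{\unip}{\mathrm{unip}}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Ga}{\mathbb G_a}
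\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbf C}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newcommand{\mf}{\mathfrak}\newcommand{\per}{[u^{\pm1}]}

\title{Categorical cyclic homology of the stack of Langlands parameters:\\ pure inner forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a circle action on the graded stack of Langlands parameters of any quasi-split $p$-adic group, and compute the resulting periodic cyclic category. Among the pieces of the category of coherent sheaves indexed by the Kottwitz set, exactly those attached to pure inner forms survive, and they survive undeformed. Over each semisimple parameter one obtains the $2$-periodic category of $\cD$-modules on the Vogan stack. For the unipotent parameters of a split group, we identify the whole category with the unipotent representations of the pure inner forms. This establishes the passage from coherent to constructible local Langlands proposed by Ben-Zvi, Chen, Helm and Nadler. The circle must be replaced by a finite cover, already for $PGL_2$.
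\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this paper is the relation between two categorical forms of the local Langlands correspondence for a quasi-split group $G$ over a $p$-adic field $F$.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & constructible form \cite{V} & coherent form \cite{FS,Z1}\\ \hline
groups & pure inner forms $G_\alpha$, $\alpha\in H^1(F,G)$ & all $G_b$, $b\in B(G)$\\
sheaves & $\cD$-modules on Vogan stacks $V_\lambda/L_\lambda$ & coherent sheaves on $\Par_G$\\
semisimple parameter $\lambda$ & fixed & varying\\ \hline
\end{tabular}
\end{center}
Ben-Zvi, Chen, Helm and Nadler proposed in \cite[\S1.3]{BCHN2} that cyclic homology leads from the right column to the left. One should take invariants for a circle action on the spectral category and invert the Chern class $u\in H^2(BS^1)$. They conjectured that this \emph{Tate construction} discards every $G_b$ except the pure inner forms, and assembles Vogan's categories into one family over the space of semisimple parameters. The Koszul duality for stacks in \cite{C2} was developed for this purpose.

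\subsubsection{} Three things separate that Koszul duality from the conjecture. First, the circle action was defined for unipotent parameters, and \cite{BCHN2} leaves its existence in general as a speculation. Second, Koszul duality concerns the formal neighborhood of a single Vogan stack. It sees neither the non-semisimple values of Frobenius nor the variation of $\lambda$. Third, one has to determine which representations the Tate construction retains. We address the first two points for all $G$ and all parameters, and the third for the unipotent parameters of all split groups.

\subsection{Statement of results}

We work over $k=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and fix a square root $v$ of the residue cardinality $q$ of $F$.

\subsubsection{} The stack $\Par_G$ of Weil--Deligne parameters $(\varphi,N)$ is a disjoint union of finite type stacks $\cY$, one for each conjugacy class of restrictions of $\varphi$ to inertia. We call them \emph{inertial components}. The closed points of the spectrum of $R=\cO(\cY)$ are the semisimple parameters in $\cY$.

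Let $t\in\Gm$ act by $N\mapsto t^{-2}N$, and write $\Phi$ for the image of Frobenius. If $n$ is sufficiently divisible, then
\[
a=(\Phi^n,v^n)\in\wh G\times\Gm
\]
is an automorphism of every point of $\cY/\Gm$. It therefore defines an action of $S^1=B\mathbb Z$. For unipotent parameters of a split group this is the $n$th power of loop rotation. The precise condition on $n$ is \emph{admissibility} (Definition \ref{adm}).

\subsubsection{} Bertoloni Meli and Koshikawa \cite{BMK} have constructed a semiorthogonal decomposition of $\Coh(\Par_G)$ indexed by $B(G)$. We write $\Bas^\alpha(\cY)\subset\Coh(\cY)$ for the piece attached to $\alpha\in H^1(F,G)\subset B(G)$. It is the spectral counterpart of the representations of $G_\alpha(F)$. For a category $\C$ we put $\C\per=\C\otimes\Perf(k\per)$, where $|u|=2$.

\begin{introthm}[Periodic cyclic sheaves on $\Par_G$]\label{A}
Let $G$ be quasi-split, let $\cY$ be any inertial component, and let $n$ be admissible. There is a canonical equivalence, compatible with the action of $R$,
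\[
\bigoplus_{\alpha\in H^1(F,G)}\Bas^\alpha(\cY)\per\ \xrightarrow{\ \simeq\ }\ \Coh(\cY/\Gm)^{\Tate}.
\]
Both sides are $\Perf(A\per)$ for an ordinary algebra $A$ which is finite over $R$ and has finite global dimension.
\end{introthm}

For a semisimple parameter $\lambda$, let $L_\lambda$ be its centralizer and $V_\lambda$ the space of its monodromy operators. A subscript $\lambda$ on an $R$-linear category denotes the objects killed by a power of the maximal ideal $\mf m_\lambda$. We write $\cD_s$ for the category of safe, i.e.\ compact, $\cD$-modules.

\begin{introthm}[Vogan's categories]\label{B}
Under the same hypotheses, for each semisimple parameter $\lambda$ in $\cY$ there is an equivalence
\[
\Coh(\cY/\Gm)^{\Tate}_\lambda\simeq\cD_s(V_\lambda/L_\lambda)\per .
\]
\end{introthm}

Let $D^{\unip}(G_b(F))$ be the category of compact objects in the derived category of unipotent representations of $G_b(F)$.

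\begin{introthm}[Unipotent representations]\label{Cc}
Let $G$ be split and $n$ admissible. There is an equivalence
\[
\Coh(\Par_G^{\unip}/\Gm)^{\Tate}\simeq\bigoplus_{\alpha\in H^1(F,G)}D^{\unip}(G_\alpha(F))\per .
\]
\end{introthm}

All three statements fail for $G=PGL_2$ and $n=1$, that is, for loop rotation itself; see Section \ref{example}.

\subsubsection{Application to categorical local Langlands.} The conjecture of Fargues and Scholze, with its expected compatibility with Eisenstein series, identifies $\Bas^\alpha$ with representations of $G_\alpha(F)$ \cite[\S1.1]{BMK}. Wherever this is known, Theorems \ref{A} and \ref{B} identify the representations of the pure inner forms supported at $\lambda$ with $\cD$-modules on $V_\lambda/L_\lambda$, after $2$-periodization. For Theorem \ref{Cc} we prove the required identification: Zhu's unipotent equivalence \cite{Z2} carries the basic Newton strata to the basic categories of \cite{BMK} (Theorem \ref{match}).

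Outside that case, Theorems \ref{A} and \ref{B} are unconditional, but their translation into representation theory depends on the categorical conjecture. Our equivalences are $2$-periodic, and we make no assertion about t-structures.

\subsubsection{Method.} On a sheaf where the center has weight $\chi$, an unramified twist by $z$ multiplies $a$ by $\chi(z)^n$. If $\chi$ has infinite order, then $a-1$ behaves like a function without critical points, and the Tate construction vanishes. This removes every $b$ with nonzero Newton point. On the remaining pieces we trivialize the circle action, and prove a smoothness statement which shows that no further equivariant objects appear. A second vanishing argument removes the non-semisimple values of Frobenius and reduces Theorem \ref{B} to \cite{C2}. Theorem \ref{Cc} rests on an identity in the affine braid group.

\subsubsection{Literature review.} The description of $\cD$-modules by circle actions on loop spaces is due to Ben-Zvi and Nadler \cite{BN}, and in the form used here to Chen \cite{C2}. Localization at a semisimple loop is developed in \cite{C1,BCHN2}. Proposition \ref{unipart} is a categorical counterpart of the comparison of unipotent and formal loops in \cite{C1}. The coherent Springer sheaf is studied in \cite{BCHN1}, and the statement that it generates the periodic category for $GL_n$ is announced in \cite[\S1.1.4]{C2}; see also \cite{BCHN2}. Eberhardt \cite{E} uses $K$-motives as another way to let the semisimple parameter vary.

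The closest recent work is \cite{BMK}, whose main theorems we use. That paper also compares its generators with constructible Springer sheaves on an individual Vogan stack, using filtered $\cD$-modules. What we add is the global circle action, the computation of the entire Tate category, and the comparison with Zhu's equivalence.

\subsection{Background and set-up}

Categories are $k$-linear, stable and idempotent complete, and functors and $\Hom$s are derived. A small category is \emph{generated} by a set of objects if it is their closure under shifts, cones and retracts.

\subsubsection{Circle actions.}\label{circle} We recall some standard facts; see \cite[\S\S3, 6]{P} and \cite[\S3.1]{C2}. An $S^1$-action on $\C$ amounts to a $k[a^{\pm1}]$-linear structure. The invariant category $\C^{S^1}$ consists of the modules in $\C$ over $k=k[a^{\pm1}]/(a-1)$. Its $\Hom$ complexes are the $S^1$-invariants of those of $\C$, so it is linear over $k[u]$. For $\C$ small we set
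\[
\C^{\Tate}=\C^{S^1}\otimes_{k[u]}k\per.
\]
Thus we take invariants before ind-completing, as in \cite{C2}. The forgetful functor has a left adjoint $\Free$, with $\Free(Y)$ lying over the cone of $a-1$ on $Y$. For $X\in\C^{S^1}$ there is a triangle
\[
\Free(X)\longrightarrow X\xrightarrow{\ u\ }X[2].
\]
In particular $u$ acts by zero on free objects. An object on which $u$ is nilpotent vanishes in $\C^{\Tate}$.

Every thick subcategory of $\C$ is $S^1$-stable, and its Tate construction is a full subcategory of $\C^{\Tate}$. A semiorthogonal decomposition of $\C$ induces one of $\C^{S^1}$, because its projection functors are $k[a^{\pm1}]$-linear.

\subsubsection{Mixed complexes.}\label{mixed} An automorphism $a$ of the identity of a classical stack $\cZ$ defines an $S^1$-action on $\cZ$, and acts on each quasi-coherent sheaf. Suppose $\cZ$ is the quotient of an affine scheme by an affine algebraic group. Resolving $k$ over $k[a^{\pm1}]$ by the Koszul complex, we may represent bounded equivariant objects by complexes with an $\cO$-linear operator $\epsilon$ of degree $-1$ such that
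\[
\epsilon^2=0,\qquad d\epsilon+\epsilon d=a-1.
\]
In this model $\Free(Y)=Y\oplus\eta Y$, with $d(\eta y)=(a-1)y-\eta\,dy$ and with $\epsilon$ given by multiplication by $\eta$.

Truncations are equivariant, and an equivariant object in degree zero is simply a sheaf on which $a=1$. Hence for a reduced closed substack $\cZ'\subset\cZ$, the category $\Coh_{\cZ'}(\cZ)^{S^1}$ is generated by the coherent sheaves on $\cZ'$ with $a=1$.

\section{The Frobenius circle action and pure inner forms}

In this section we prove Theorem \ref{A}. We construct the action in Section \ref{s21}, prove the vanishing result in Section \ref{s22}, and treat the surviving pieces in Section \ref{s23}.

\subsection{Construction of the action}\label{s21}

\subsubsection{} We use a form of ${}^LG$ with finitely many components. Fix the restriction $\varphi_I$ of a parameter to inertia, and let $H\subset\wh G$ be its centralizer, a possibly disconnected reductive group. The possible images of Frobenius form a coset $H\theta$ in the normalizer of $H$ in ${}^LG$. The inertial component is
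\[
\cY=\{(\Phi,N)\in H\theta\times\mf h:\ \Ad(\Phi)N=qN\}/H .
\]
These equations define a complete intersection, so the derived and classical zero loci agree \cite[\S3]{Z1}. We put $\cZ=\cY/\Gm$.

Since $\varphi_I$ has finite image, $\theta^n\in H$ for some $n\ge1$. Then $a=(\Phi^n,v^n)\in H\times\Gm$ fixes $(\Phi,N)$, and defines an automorphism of the identity of $\cZ$. For sufficiently divisible $n$ it does not depend on the lift of Frobenius. An $H$-invariant function is unchanged by $N\mapsto q^nN$, so it does not depend on $N$. Thus $R=\cO(H\theta)^H$.

\begin{defn}\label{adm}
An integer $n$ with $\theta^n\in H$ is \emph{admissible} if $a$ lies in the identity component of the automorphism group at every point of $\cZ$, and at every point of $\Par_M/\Gm$ lying over $\cZ$, for each standard Levi subgroup $M$.
\end{defn}

The automorphism groups in a finite type stack have a bounded number of components. Hence all sufficiently divisible $n$ are admissible.

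\subsubsection{}\label{loop} For a parabolic $P$ with Levi $M$, the spectral Eisenstein functor is $\Eis_P=\mathsf p_*\mathsf q^*$, where
\[
\Par_M\xleftarrow{\ \mathsf q\ }\Par_P\xrightarrow{\ \mathsf p\ }\Par_G .
\]
The middle stack is derived, so to make this diagram equivariant we describe the action through loop spaces. Let
\[
\Gamma=\{(h\theta^j,\ j\bmod n):h\in H,\ j\in\mathbb Z\}\subset{}^LG\times\mathbb Z/n ,
\]
an extension of $\mathbb Z/n$ by $H$. Then
\[
\cZ=\cL\big(\mf h/(\Gamma\times\Gm)\big)\times_{\cL B(\mathbb Z/n\times\Gm)}B\Gm ,
\]
where $B\Gm$ maps to the loop $(1,v)$. Let $S^1$ act on the two loop spaces by the $n$th power of rotation, and on $B\Gm$ by the automorphism $v^n$. The maps are equivariant, and the induced action on $\cZ$ is the one defined by $a$.

A parameter for $P$ can be conjugated so that $\varphi_I$ takes values in ${}^LM$, and we may then choose $\theta\in{}^LM$. The same formula describes the inertial components for $M$ and $P$, with $H$ replaced by $H\cap\wh M$ and $H\cap\wh P$. It is functorial in the group. Therefore the $\Gm$-equivariant version of $\Eis_P$ is $S^1$-equivariant.

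\subsection{Weights of infinite order}\label{s22}

Let $Z(M)$ denote the Galois invariants in the center of $\wh M$, and $Z_M$ its identity component. Sheaves on $\Par_M$ and on $\Par_M/\Gm$ decompose according to their \emph{weight} $\chi\in X^*(Z(M))$. The following is an analogue of the vanishing of matrix factorizations for a function with no critical points.

\begin{prop}\label{vanish}
Let $\cZ_M$ be an inertial component of $\Par_M/\Gm$, and let $\chi$ be a weight of infinite order. Then $u$ acts by zero on every $X\in\Coh(\cZ_M)^{S^1}$ of weight $\chi$.
\end{prop}
\begin{proof}
Choose $\mu:\Gm\to Z_M$ with $e=n\langle\chi,\mu\rangle\ne0$. Let $U\subset\Gm$ be the complement of the nontrivial $e$th roots of unity, with coordinate $t$. The map
\[
\tau:U\times\cZ_M\to\cZ_M,\qquad(t,\Phi,N)\mapsto(\mu(t)\Phi,N)
\]
is affine. Represent $X$ by a mixed complex $(X,\epsilon)$ of weight $\chi$, and let $Y=\tau_*(\cO_U\boxtimes X)$. Since $\mu(t)$ is central, $a$ acts on $Y$ by $t^ea_X$. Hence
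\[
a_Y-1=(t^e-1)+t^e(d\epsilon+\epsilon d).
\]
Evaluation at $t=1$ gives by adjunction an equivariant map of quasi-coherent complexes
\[
\Free(Y)\to X,\qquad y+\eta y'\mapsto y(1)+\epsilon y'(1).
\]
Put $\eta'y=\eta y-t^e\epsilon y$. Then $d(\eta'y)=(t^e-1)y-\eta'dy$, and our map kills $\eta'Y$. On underlying complexes it is therefore the map from the cone of $t^e-1$ on $Y$ to $X$. This is a quasi-isomorphism, as $t^e-1$ has a single simple zero on $U$. So $X$ is free as a quasi-coherent object, and $u$ acts on it by zero.
\end{proof}

\subsection{Basic sheaves}\label{s23}

\subsubsection{} A weight $\chi\in X^*(Z(M))$ is \emph{strictly $P$-dominant} if the associated rational character of $\wh M$ is positive on the coroots belonging to the unipotent radical of $\wh P$. Following \cite{BMK}, we let $\Bas(\Par_G)\subset\Coh(\Par_G)$ be the right orthogonal of all objects $\Eis_P(X)$ with $P\neq G$ and $X$ of strictly $P$-dominant weight.

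An element $b\in B(G)$ determines a standard parabolic $P_b$ with Levi $M_b$ and a strictly $P_b$-dominant weight $\chi_b$. It is basic when $M_b=G$. By Kottwitz's classification, $\chi_b$ has finite order exactly when $b\in H^1(F,G)$. For such $b=\alpha$, the category $\Bas^\alpha$ is the summand of $\Bas$ of weight $\chi_\alpha$. We state the main results of \cite[\S1.1]{BMK} for compact objects.

\begin{thm}[Bertoloni Meli--Koshikawa]\label{bmk}\leavevmode
\begin{enumerate}
\item The functor $\Eis_{P_b}$ is fully faithful on the weight $\chi_b$ summand of $\Bas(\Par_{M_b})$. The images form a semiorthogonal decomposition of $\Coh(\Par_G)$, with no maps from the piece $b$ to the piece $b'$ unless $b\le b'$. The same holds for the opposite parabolics and the opposite order.
\item For $b$ basic, the piece $b$ is generated by mutually orthogonal objects $\Eis_P(\mathcal C)$ whose endomorphism algebras are concentrated in degree zero. Here $\mathcal C$ is the family of unramified twists of a simple cuspidal sheaf on $\Par_M$, whose weight is that of a basic element of $B(M)$ mapping to $b$.
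\item A simple cuspidal sheaf on $\Par_M$ is the direct image of a vector bundle $\mathcal V$ on an essentially discrete Vogan stack $V/L$. It is determined by its restriction to the open orbit, which is an irreducible representation of the stabilizer.
\end{enumerate}
\end{thm}

In (3) the stabilizer of a point of the open orbit has identity component $Z_M$. The family $\mathcal C$ is the direct image of $\cO\boxtimes\mathcal V$ under the twisting map $Z_M\times V/L\to\Par_M$. Parametrizing the twists by an isogenous torus only changes multiplicities.

Let $\cS$ be the sum of the generators in (2) which lie on $\cY$ and have $b\in H^1(F,G)$. The corresponding sheaves $\mathcal C$ have weights of finite order. The sum is finite, because an inertial component contains finitely many discrete parameters up to unramified twist. Put $A=\End(\cS)$. This is an ordinary algebra, finite over $R$, and
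\[
\bigoplus_\alpha\Bas^\alpha(\cY)\simeq\Perf(A).
\]

\begin{lemma}\label{lift}
Each sheaf $\mathcal C$ has a $\Gm$-equivariant structure. If its weight $\chi$ has finite order and $n$ is admissible, this structure can be chosen so that $a=1$.
\end{lemma}
\begin{proof}
Let $s$ be the value of Frobenius on $V/L$, and let $N$ lie in the open orbit. The graded Jacobson--Morozov theorem gives $h:\Gm\to L$ with $\Ad(h(t))N=t^2N$. The stabilizer of $(s,N)$ in $L\times\Gm$ has identity component $Z_M\times\{(h(t),t)\}$. For admissible $n$ we therefore have $s^n=z\,h(v^n)$ with $z\in Z_M$.

It follows that $h(v^n)$ is central in $L$ and acts on $V$ by $q^n$. As $v$ has infinite order, $h$ is central and acts on $V$ with weight $2$. We make $\mathcal V$ equivariant for $L\times\Gm$ by letting $(h(t),t)$ act trivially. On the twist of $\mathcal V$ by $x\in Z_M$, the element $a=x^nz\cdot(h(v^n),v^n)$ acts by $\chi(x^nz)$. If $\chi$ has finite order this is $1$, since $Z_M$ is connected.
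\end{proof}

The next argument is in the spirit of Lunts's proof that categories of coherent sheaves on schemes are smooth \cite{L}.

\begin{lemma}\label{smooth}
The algebra $A$ is perfect as a bimodule over itself. In particular it has finite global dimension.
\end{lemma}
\begin{proof}
The basic pieces lie at one end of the first decomposition in Theorem \ref{bmk}(1), and at the other end of the second. So the inclusion $\Perf(A)\subset\Coh(\cY)$ has both adjoints. Consequently $\Hom(\cS,X)$ and $\Hom(X,\cS)$ are perfect $A$-modules for every coherent $X$.

Let $\omega$ be the dualizing complex of $\cY$, which is a shifted line bundle, and let $\mathbb D$ be Grothendieck duality. Consider the functor $\Psi=\Hom_{\cY\times\cY}(\cS\boxtimes\mathbb D\cS,-)$ with values in $A$-bimodules. We have
\[
\Psi(X\boxtimes X')=\Hom(\cS,X)\otimes\Hom(\mathbb DX',\cS).
\]
External products generate $\Coh(\cY\times\cY)$ by \cite[\S4.2]{DG}, so $\Psi$ takes coherent complexes to perfect bimodules. On the other hand,
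\[
\Psi(\Delta_*\omega)=\Hom(\cS\otimes\mathbb D\cS,\omega)=A .
\]
The diagonal $\Delta$ is affine, so up to a shift $\Delta_*\omega$ is a filtered union of coherent sheaves $K_i$. Hence $A=\varinjlim\Psi(K_i)$, and the terms are uniformly bounded below.

The ring $A\otimes A^{\mathrm{op}}$ is noetherian, so $A$ has a resolution by finite free bimodules. Therefore $\Hom_{A\otimes A^{\mathrm{op}}}(A,-)$ commutes with this colimit. The identity of $A$ factors through some $\Psi(K_i)$, and so $A$ is perfect.
\end{proof}

\subsubsection{Proof of Theorem \ref{A}.} By Lemma \ref{lift}, the generators of all the pieces in Theorem \ref{bmk} lift to $\cZ$. Let $\C_b\subset\Coh(\cZ)$ be generated by the lifts belonging to $b$, together with their twists $\langle j\rangle$ by characters of $\Gm$. The $\C_b$ are semiorthogonal. They generate $\Coh(\cZ)$, since an ind-coherent sheaf orthogonal to all of them pulls back to zero on $\cY$. By Section \ref{circle}, each object of $\Coh(\cZ)^{S^1}$ has a finite filtration with subquotients in the categories $\C_b^{S^1}$.

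By Section \ref{loop}, $\Eis_{P_b}$ identifies $\C_b$ equivariantly with a category of sheaves of weight $\chi_b$ on $\Par_{M_b}/\Gm$. Proposition \ref{vanish} gives $\C_b^{\Tate}=0$ unless $b\in H^1(F,G)$. So we may replace $\Coh(\cZ)$ by the subcategory generated by the objects $\cS\langle j\rangle$.

By Lemma \ref{lift} and the equivariance of $\Eis_P$, the automorphism $a$ acts on $\cS\langle j\rangle$ by $v^{nj}$. These scalars are distinct and $a$ is natural, so the $\cS\langle j\rangle$ are mutually orthogonal. In particular $\End_\cZ(\cS)=A$. For $j\ne0$, the operator $a-1$ is invertible on the category generated by $\cS\langle j\rangle$, which therefore has no nonzero equivariant objects.

It remains to treat the category generated by $\cS$. It consists of the graded objects of $\bigoplus\Bas^\alpha$ on which $a$ is unipotent, so it is independent of our choices. Forgetting the grading identifies it with $\Perf(A)$. An ordinary algebra has no negative Hochschild cohomology. Hence an $S^1$-action on $\Perf(A)$ is determined, up to a contractible choice, by the central unit $a\in A$. Here $a=1$, so the action is canonically trivial, and
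\[
\Perf(A)^{S^1}=\on{Fun}(BS^1,\Perf(A)).
\]
By Lemma \ref{smooth}, truncations preserve $\Perf(A)$. Since $BS^1$ is simply connected, a local system concentrated in one degree is constant. Thus the constant local system $A$ generates $\Perf(A)^{S^1}$. Its endomorphism algebra is $A[u]$, and inverting $u$ proves the theorem.\qed

\section{Koszul duality on Vogan stacks}

In this section we prove Theorem \ref{B}. In Section \ref{s31} we show that only the Vogan stack contributes to the category over $\lambda$. In Section \ref{s32} we apply Koszul duality to its formal neighborhood.

Represent $\lambda$ by a semisimple element $s\in H\theta$. Put $L=Z_H(s)$ and $V=\ker(\Ad(s)-q)\subset\mf h$. The group $L$ has finitely many orbits on $V$. The reduced fiber of $\cZ$ over $\lambda$ will be denoted $\cZ_\lambda$. It contains $\mathbb V=V/(L\times\Gm)$ as a closed substack.

\subsection{The unipotent part of Frobenius}\label{s31}

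\begin{lemma}\label{ga}
Let $K$ be an affine algebraic group and $W$ a finite-dimensional representation. Let $a\in K$ be a central element which acts trivially on $W$ and is not semisimple. Then $u$ is nilpotent on every coherent sheaf $E$ on $W/K$ with $a=1$.
\end{lemma}
\begin{proof}
The closed subgroup generated by $a$ is $\Sigma\times\Ga$, with $\Sigma$ diagonalizable. Put $K'=K/\Sigma$ and $K''=K'/\Ga$, so that $E$ is a sheaf on $W/K''$. Quasi-coherent sheaves on $W/K''$ have finite homological dimension, as $W$ is smooth and $k$ has characteristic zero. So $E$ has a finite injective resolution there. Each term $I$ is a retract of its coinduction $\cO(K'')\otimes I$ from $W$.

The $\Ga$-torsor $K'\to K''$ is trivial, since its base is affine. The operator $f(x)\mapsto f(x+1)-f(x)$ on $k[x]$ is surjective, and its kernel is the constants. We obtain an exact sequence
\[
0\to\cO(K'')\otimes I\to\cO(K')\otimes I\xrightarrow{\ a-1\ }\cO(K')\otimes I\to0 .
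\]
Thus $\Free(\cO(K')\otimes I)$ has a single cohomology sheaf, and is isomorphic to $\cO(K'')\otimes I[1]$. Hence $u$ acts by zero on each $I$, and nilpotently on $E$.
\end{proof}

\begin{prop}\label{unipart}
We have $\Coh_{\mathbb V}(\cZ)^{\Tate}=\Coh_{\cZ_\lambda}(\cZ)^{\Tate}=\Coh(\cZ)^{\Tate}_\lambda$.
\end{prop}
\begin{proof}
The middle category is generated by sheaves killed by $\mf m_\lambda$, by Section \ref{mixed}. Conversely, an object killed by a power of $\mf m_\lambda$ is a retract of its tensor product with the Koszul complex on high powers of generators of $\mf m_\lambda$. This proves the second equality.

By Jordan decomposition, the points of $\cZ_\lambda$ are the pairs $(s\exp\xi,N)$ with $\xi\in\mf l$ nilpotent and $N\in V^\xi$. Order the nilpotent $L$-orbits compatibly with closure. We get reduced closed substacks $\mathbb V=\cZ_0\subset\dots\subset\cZ_r=\cZ_\lambda$ with
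\[
\cZ_i\smallsetminus\cZ_{i-1}=V^\xi/(Z_L(\xi)\times\Gm),\qquad\xi\ne0.
\]
On this stratum $a=(s^n,v^n)\exp(n\xi)$, so Lemma \ref{ga} applies.

Let $E$ be a coherent sheaf on $\cZ_i$ with $a=1$, where $i\ge1$. By Section \ref{mixed} and induction, it suffices to show that $E$ belongs to $\Coh_{\cZ_{i-1}}(\cZ)^{\Tate}$. By Lemma \ref{ga}, some power $u^d:E\to E[2d]$ vanishes on $\cZ\smallsetminus\cZ_{i-1}$. It therefore lifts to an equivariant map $E\to R\Gamma_{\cZ_{i-1}}E[2d]$.

Write $\cZ_{i-1}$ as the zero set of an equivariant map $f$ to a representation $Q$ of $H\times\Gm$. Let $K_m$ be the dual of the perfect complex $f^*(\cO_Q/\mf m_0^m)$, where $\mf m_0$ is the ideal of the origin. Then $R\Gamma_{\cZ_{i-1}}E=\varinjlim K_m\otimes E$, and the terms are uniformly bounded. We can arrange that $a=1$ on the relevant subquotients as follows. The cohomology sheaves of the bounded equivariant complex $R\Gamma_{\cZ_{i-1}}E$ have $a=1$, and each is a filtered union of coherent sheaves supported on $\cZ_{i-1}$.

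We claim that any equivariant map from a coherent object $X$ to a bounded equivariant complex $Y$ supported on $\cZ_{i-1}$ factors through an object of $\Coh_{\cZ_{i-1}}(\cZ)^{S^1}$. If $Y$ is a shifted sheaf, this holds because equivariant $\Hom(X,-)$ commutes with filtered colimits of sheaves. In general choose a truncation triangle $Y'\to Y\to Y''$ and use induction on the amplitude. The map $X\to Y''$ factors through a supported coherent object $X''$. The induced map from $X_1=\on{fib}(X\to X'')$ to $Y'$ factors through a supported coherent object $X'$. Then $X\to Y$ factors through the pushout $X\sqcup_{X_1}X'$, which is an extension of $X''$ by $X'$. This proves the claim.

Hence $u^d:E\to E[2d]$ factors through $\Coh_{\cZ_{i-1}}(\cZ)^{S^1}$. After $u$ is inverted, $E$ is a retract of an object of that category.
\end{proof}

\subsection{Formal loops}\label{s32}

Let $X=V/L$, and let $z:X\to\wh\cL X$ be the inclusion of the constant loops. Theorem 1 of \cite{C2} identifies the graded Tate construction of $\Coh(\wh{\mathbb T}_X[-1])$ with $\cD_s(X)$, and takes $z_*E$ to the induced $\cD$-module $\on{ind}(E)$. We need its ungraded form.

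\begin{prop}\label{kd}
For the $n$th power of loop rotation, $\Coh(\wh\cL X)^{\Tate}\simeq\cD_s(X)\per$, with $z_*E\mapsto\on{ind}(E)$.
\end{prop}
\begin{proof}
The exponential map identifies $\wh\cL X$ with $\wh{\mathbb T}_X[-1]$, and loop rotation acts through $B\Ga$ \cite{BN}. The $n$th power map induces an automorphism of $B\Ga$, so we may assume $n=1$.

By Section \ref{mixed}, the left side is generated by the objects $z_*E$ with $E\in\Coh(X)$. These are equivariant for $B\Ga\rtimes\Gm$, where $\Gm$ now scales the odd tangent directions. Since $\cO(B\Ga)=C^\bullet(S^1;k)$, the $S^1$-equivariant $\Hom$ between two of them is the direct sum, over all weight shifts, of the $B\Ga\rtimes\Gm$-equivariant $\Hom$s. Inverting $u$ identifies the weight shifts with the even cohomological shifts. So the Tate category is the $2$-periodization of the graded Tate category.
\end{proof}

\subsubsection{} Let $\Sigma\subset L\times\Gm$ be the closed subgroup generated by $\sigma=(s^n,v^n)$, and put $\Sigma_0=\Sigma\cap L$. The group $\Sigma$ is diagonalizable and central, and acts trivially on $V$. The next statement does not require $n$ to be admissible.

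\begin{prop}\label{local}
The category $\Coh(\cZ)^{\Tate}_\lambda$ is equivalent to the summand of $\cD_s(V/L)\per$ on which $\Sigma_0$ acts trivially.
\end{prop}
\begin{proof}
Consider the map
\[
\{(g,N)\in L\times V:gN=N\}/(L\times\Gm)\longrightarrow\cZ,\qquad(g,N)\mapsto(sg,N).
\]
The map $L/L\to H\theta/H$ is \'etale at $g=1$, because $1-\Ad(s)$ is invertible on $\mf h/\mf l$. For $g$ near $1$, the operator $\Ad(sg)-q$ is invertible on the $L$-stable complement of $V$ given by the other eigenspaces of $s$. So our map identifies the completion along $g=1$ with the completion of $\cZ$ along $\mathbb V$. It identifies $a$ with $\sigma g^n$. By Proposition \ref{unipart} we may compute on this completion.

Its category of coherent sheaves decomposes according to the characters $\psi$ of $\Sigma$. On the summand $\psi$, the operator $a-\psi(\sigma)$ is nilpotent. As $\sigma$ generates a dense subgroup of $\Sigma$, only the summand $\psi=1$ has nonzero equivariant objects.

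Since $v$ has infinite order, $\Sigma$ surjects onto $\Gm$, and $(L\times\Gm)/\Sigma=L/\Sigma_0$. The summand $\psi=1$ is therefore the $\Sigma_0$-invariant summand of $\Coh(\wh\cL(V/L))$. On it $a=g^n$ is the $n$th power of loop rotation. Now apply Proposition \ref{kd}. On both sides, the $\Sigma_0$-invariant summand is generated by the objects attached to $\Sigma_0$-invariant sheaves $E$.
\end{proof}

\subsubsection{Proof of Theorem \ref{B}.} It remains to show that for admissible $n$, the group $\Sigma_0$ acts trivially on all $\cD$-modules on $V/L$. The simple ones are the intermediate extensions of equivariant local systems on orbits. So it is enough to prove $\Sigma_0\subset Z_L(N)^\circ$ for every $N\in V$.

Admissibility gives $\Sigma\subset Z_{L\times\Gm}(N)^\circ$. A Jacobson--Morozov cocharacter $h$ for $N$ gives a section $t\mapsto(h(t),t)$ of the projection $Z_{L\times\Gm}(N)\to\Gm$. Hence $Z_{L\times\Gm}(N)^\circ=Z_L(N)^\circ\rtimes\Gm$, and its intersection with $L$ is $Z_L(N)^\circ$.\qed

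\section{Unipotent representations}

In this section $G$ is split, and $\Par_G$ stands for the unipotent component. We recall the unipotent correspondence in Section \ref{s41}, prove a braid group identity in Section \ref{s42}, and deduce Theorem \ref{Cc} in Section \ref{s43}. We ignore cohomological shifts, which do not affect the subcategories that objects generate.

\subsection{The unipotent correspondence}\label{s41}

Let $\wt W=X^*(\wh T)\rtimes W$ be the extended affine Weyl group, with base alcove $\mf a$. Let $\Br_G$ be its braid group, with standard elements $T_w$. The \emph{Newton point} of $w$ is the rational vector $\nu$ such that $w^m$ is the translation $t^{m\nu}$ for sufficiently divisible $m$.

Put $\wt{\mathcal N}_G=\wh{\mf n}/\wh B$, and let $\St_G=\wt{\mathcal N}_G\times_{\wh{\mf g}/\wh G}\wt{\mathcal N}_G$ be the derived Steinberg stack. The base change of $\St_G\to\wt{\mathcal N}_G\times\wt{\mathcal N}_G$ along the graph of multiplication by $q$ is $\Par_G\times_{\wh{\mf g}/\wh G}\wt{\mathcal N}_G$. Pulling back to this stack and pushing forward defines
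\[
\Ch_G:\Coh(\St_G)\to\Coh(\Par_G).
\]
We use the following results.
\begin{enumerate}
\item[(U1)] \cite{B,BR,BL} Under Bezrukavnikov's monoidal equivalence, the standard objects of the affine Hecke category give a homomorphism $\beta\mapsto K_\beta$ from $\Br_G$ to the isomorphism classes of invertible objects of $\Coh(\St_G)$. We write $K_w$ for the image of $T_w$. For dominant $\mu$, the object $K_{t^\mu}$ is the line bundle on the diagonal attached to the character $\mu$ of $\wh B$. For a finite simple reflection $s$, the object $K_s$ is the Bezrukavnikov--Riche kernel. It is a line bundle on the locus where the two Borel subgroups lie in a common minimal parabolic of type $s$, given by the same formula for all groups.
\item[(U2)] \cite[Thm.~1.6 and its construction]{Z2} There is an equivalence $\mathbb L_G$ from the category of compact unipotent sheaves on the stack of $G$-isocrystals to $\Coh(\Par_G)$. The Newton stratum $b$ carries $D^{\unip}(G_b(F))$, and the basic strata are closed. The equivalence is the trace of Frobenius on Bezrukavnikov's equivalence. Thus the objects $\Ch_G(K_w)$ generate, and $\Ch_G(K_\beta)$ depends only on the conjugacy class of $\beta$. If $w$ has minimal length in its conjugacy class, then $\mathbb L_G^{-1}\Ch_G(K_w)$ is extended by zero from the stratum containing $w$; see also \cite[Thm.~3.5]{H}.
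\item[(U3)] \cite[Thm.~A]{HN1} Every $w\in\wt W$ can be brought to minimal length in its class by a sequence of conjugations by simple reflections, none of which increases the length. The elements of minimal length in a class $c$ are strongly conjugate, so they give conjugate elements of $\Br_G$. We write $T_c$ for any of these, and $K_c$ for its image.
\end{enumerate}
The normalization in (U1) fixes our labeling of $B(G)$. Other sign conventions preserve the subset $H^1(F,G)$.

\begin{lemma}\label{gen}
The objects $\Ch_G(K_c)$, for $c$ a conjugacy class of $\wt W$, generate $\Coh(\Par_G)$.
\end{lemma}
\begin{proof}
This is the usual Deligne--Lusztig reduction. If $\ell(sws)=\ell(w)$, then $T_w$ and $T_{sws}$ are conjugate. If $\ell(sws)=\ell(w)-2$, then $T_w$ is conjugate to $T_{sws}T_s^2$. Since $K_s*K_s$ lies in the category generated by $K_s$ and $K_1$, the object $\Ch_G(K_w)$ then lies in the category generated by $\Ch_G(K_{sw})$ and $\Ch_G(K_{sws})$. Now use (U3) and induction on the length.
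\end{proof}

\subsection{Minimal length elements and Eisenstein series}\label{s42}

Fix a standard parabolic $P$ with Levi $M$. The following lemma lifts to the braid group the comparison of the Iwahori--Matsumoto and Bernstein presentations of the cocenter due to He and Nie \cite{HN2}. We prove it by alcove walks, as in \cite{G}.

\begin{lemma}\label{braid}
There is a homomorphism $j:\Br_M\to\Br_G$ with $j(T^M_s)=T_s$ for the finite simple reflections of $M$, and $j(T^M_{t^\mu})=T_{t^\mu}$ for $G$-dominant $\mu$. Suppose $c'$ is a conjugacy class of $\wt W_M$ whose Newton point $\nu$ is central in $M$ and strictly $P$-dominant. If $c$ is the class of $\wt W$ containing $c'$, then $j(T^M_{c'})$ is conjugate to $T_c$.
\end{lemma}
\begin{proof}
Call a wall \emph{inner} if it belongs to a root of $M$, and \emph{outer} otherwise. Choose an $M$-central, strictly $P$-dominant vector $\nu$. It is parallel to the inner walls and determines a positive side of each outer wall. These sides do not depend on $\nu$, and are preserved by $\wt W_M$.

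For $y,y'\in\wt W$ put
\[
J(y,y')=T_{z^{-1}y}^{-1}\,T_{z^{-1}y'},\qquad z=t^{-r\nu}y,
\]
with $r$ large and divisible. A reduced expression $y^{-1}y'=s_1\cdots s_m\omega$, with $\ell(\omega)=0$, defines a gallery from $y\mf a$ to $y'\mf a$. For any $z$, the displayed product equals $T_{s_1}^{\pm1}\cdots T_{s_m}^{\pm1}T_\omega$, where the sign is $+$ when the step moves away from $z\mf a$. For our $z$, the sign is $+$ at every inner wall, and at an outer wall it is $+$ exactly when the step is in the positive direction. So $J$ is independent of $r$, and:
\begin{enumerate}
\item[(a)] $J(xy,xy')=J(y,y')$ for $x\in\wt W_M$;
\item[(b)] $J(y,y')J(y',y'')=J(y,y'')$ if no inner wall separates $y'\mf a$ from both $y\mf a$ and $y''\mf a$;
\item[(c)] $J(y,y')=T_{y^{-1}y'}$ if every outer wall between $y\mf a$ and $y'\mf a$ is crossed positively.
\end{enumerate}
By (a) and (b), $j(T^M_x)=J(1,x)$ defines a homomorphism. By (c) it has the stated values.

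Now let $\nu$ be the Newton point of $c'$, and let $x\in c'$. The transformation $t^{-\nu}x$ has finite order, so there is a point $e$ with $xe=e+\nu$. Choose an $M$-alcove $D$ minimizing the number of inner walls between $D$ and $xD$. Let $D'$ be the $M$-alcove which has $e$ in its closure and lies on the same side as $D$ of every inner wall through $e$. Each inner wall separating $D'$ from $xD'$ passes through $e$, and so separates $D$ from $xD$. Thus $D'$ is also a minimizer. After conjugating in $\wt W_M$ we may assume that $D'$ contains $\mf a$. Then $x$ has minimal length in $c'$.

Choose $y\in\wt W$ such that $y\mf a\subset D'$ and $e$ lies in the closure of $y\mf a$. The closure of $xy\mf a$ contains $e+\nu$, so all outer walls between $y\mf a$ and $xy\mf a$ are crossed positively. Put $w=y^{-1}xy$ and $g=J(1,y)$. Properties (a)--(c) give
\[
T_w=J(y,xy)=J(y,1)\,J(1,x)\,J(x,xy)=g^{-1}\,j(T^M_x)\,g .
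\]

Finally we check that $w$ has minimal length in $c$. The signed number $d$ of outer walls between $y'\mf a$ and $xy'\mf a$ does not depend on $y'$, since signed counts are additive and $x$ preserves the signs. The number of inner walls between them is at least $\ell_M(x)$. Hence $\ell(y'^{-1}xy')\ge\ell_M(x)+d=\ell(w)$ for every $y'\in\wt W$.
\end{proof}

\begin{prop}\label{eis}
For $c'$ and $c$ as in Lemma \ref{braid}, we have $\Ch_G(K_c)\simeq\Eis_P\Ch_M(K^M_{c'})$.
\end{prop}
\begin{proof}
We have $\wt{\mathcal N}_G=\wt{\mathcal N}_M\times_{\wh{\mf m}/\wh M}\wh{\mf p}/\wh P$. Put
\[
\St_P=\wt{\mathcal N}_G\times_{\wh{\mf p}/\wh P}\wt{\mathcal N}_G=\St_M\times_{\wh{\mf m}/\wh M}\wh{\mf p}/\wh P ,
\]
with its maps $\pi:\St_P\to\St_M$ and $\iota:\St_P\to\St_G$. Both $\pi^*$ and $\iota_*$ are monoidal for convolution. By the formulas in (U1),
\[
\iota_*\pi^*K^M_\beta\simeq K_{j(\beta)}
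\]
when $\beta=T^M_s$, and when $\beta=T^M_{t^\mu}$ with $\mu$ dominant for $G$. These elements generate $\Br_M$, by the Bernstein presentation. So the formula holds for all $\beta$.

Define $\Ch_P:\Coh(\St_P)\to\Coh(\Par_P)$ in the same way as $\Ch_G$. Base change along the graph of $q$ gives $\Ch_G\iota_*\simeq\mathsf p_*\Ch_P$. The identity
\[
\Par_P\times_{\wh{\mf p}/\wh P}\wt{\mathcal N}_G=\Par_P\times_{\Par_M}\big(\Par_M\times_{\wh{\mf m}/\wh M}\wt{\mathcal N}_M\big)
\]
and base change give $\Ch_P\pi^*\simeq\mathsf q^*\Ch_M$. Therefore $\Ch_G(K_{j(\beta)})\simeq\Eis_P\Ch_M(K^M_\beta)$. Now apply Lemma \ref{braid} and (U2).
\end{proof}

\subsection{The basic strata}\label{s43}

\begin{thm}\label{match}
For each basic $b$, the equivalence $\mathbb L_G$ identifies $D^{\unip}(G_b(F))$ with the summand of $\Bas(\Par_G)$ of weight $\chi_b$.
\end{thm}
\begin{proof}
Let $\mathbf B_G$ be the category generated by the $\Ch_G(K_c)$ for which $c$ has central Newton point. Let $\mathbf E_G$ be generated by the remaining ones. By (U2), the objects of $\mathbf B_G$ correspond to sheaves on the closed basic locus, and those of $\mathbf E_G$ to sheaves extended by zero from its complement. So $\Hom(\mathbf E_G,\mathbf B_G)=0$.

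By Lemma \ref{gen} the two categories form a semiorthogonal decomposition. Hence $\mathbf B_G=\mathbf E_G^\perp$, and $\mathbf B_G$ is the image of all the sheaves on the basic locus. The weight of $\Ch_G(K_c)$ is the image of $c$ in $X^*(Z(G))$. So it suffices to prove $\mathbf B_G=\Bas(\Par_G)$.

Let $c$ be a class with noncentral Newton point. It contains an element whose Newton point $\nu$ is dominant. That element lies in $\wt W_M$, where $M\ne G$ is the centralizer of $\nu$. So $c$ arises as in Lemma \ref{braid}. By Proposition \ref{eis}, it follows that
\begin{equation}\label{star}
\mathbf E_G\text{ is generated by the }\Eis_P(X)\text{ with }P\ne G\text{ and }X\in\mathbf B_M\text{ of strictly $P$-dominant weight.}
\end{equation}
By the definition of basic sheaves, this gives $\Bas(\Par_G)\subset\mathbf E_G^\perp=\mathbf B_G$.

This inclusion holds for every split group, in particular for each Levi $M$. Using \eqref{star} again, we see that $\mathbf E_G$ contains every non-basic piece in Theorem \ref{bmk}(1). The right orthogonal of these pieces is $\Bas(\Par_G)$. Hence $\mathbf B_G=\mathbf E_G^\perp\subset\Bas(\Par_G)$.
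\end{proof}

Theorem \ref{Cc} follows from Theorem \ref{A} and Theorem \ref{match}, applied to the elements $b\in H^1(F,G)$.

\subsection{Example: $PGL_2$}\label{example}

Let $G=PGL_2$, so that $\wh G=SL_2$. The other pure inner form is $D^\times/F^\times$, where $D$ is the quaternion division algebra. Its irreducible unipotent representations are its two unramified characters. The admissible integers are the even ones. For these, Theorem \ref{Cc} gives
\[
\Coh(\Par^{\unip}_G/\Gm)^{\Tate}\simeq\Perf(\mathcal H\per)\oplus\Perf(k\per)\oplus\Perf(k\per),
\]
where $\mathcal H$ is the Iwahori--Hecke algebra.

Put $h(t)=\on{diag}(t,t^{-1})$, and let $\lambda_\pm$ be the parameters with $s=\pm h(v)$. In both cases the Vogan stack is $\mathbb A^1/\Gm$, with $\Gm$ acting by weight $2$. It carries three simple $\cD$-modules. The delta module and the structure sheaf account for the two constituents of a reducible principal series. The third has monodromy $-1$ around the origin, and accounts for a character of $D^\times/F^\times$. The center of $SL_2$ acts on it nontrivially.

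Now take $n=1$, which is loop rotation itself. The groups in Proposition \ref{local} are as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
 & $\Sigma$ & $\Sigma_0$ & surviving simple $\cD$-modules\\ \hline
$\lambda_+$ & $\{(h(t),t)\}$ & $1$ & $3$\\
$\lambda_-$ & $\{(\pm h(t),t)\}$ & $\{\pm1\}$ & $2$
\end{tabular}
\end{center}
Indeed, $a$ acts on the graded lifts of the cuspidal sheaf at $\lambda_-$ by the scalars $-v^j$, none of which is $1$. The Tate construction for loop rotation therefore keeps only one of the two characters of $D^\times/F^\times$. The double cover of the circle is needed to see both.

\end{document}
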